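\documentclass[12pt]{amsart}
\usepackage[a4paper, left=28mm, right=28mm, top=28mm, bottom=34mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cond}[thm]{Condition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\title[Hasse principle for $K3$ surfaces]{The Hasse principle for $K3$ surfaces with a genus one fibration, up to extension of the constant field}
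\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be the function field of a curve over $\overline{\F}_p$, where $p\geq5$. We prove the Hasse principle for rational points on $K3$ surfaces over $K$ of Picard number two with a genus one fibration of index prime to $p$, under mild non-isotriviality assumptions. The rational points are Zariski dense when they exist. The result is unconditional, puts no restriction on bad reduction, and extends to elliptic surfaces of Kodaira dimension one. For larger Picard numbers, we deduce the same conclusion from the Birch and Swinnerton-Dyer conjecture. We use a moment computation and the Chebotarev density theorem to find a fiber whose $L$-function has a simple central zero, with the corresponding Tate class in a prescribed position. The Gross--Zagier formula then yields a rational point on that fiber.
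\end{abstract}
\maketitle

\section{Introduction}\label{intro}

The purpose of this paper is to construct rational points on $K3$ surfaces over global function fields, allowing a finite extension of the field of constants. Taelman \cite{Taelman} and Ito \cite{Ito} showed that such an extension leaves enough freedom to prescribe the transcendental $L$-function of a $K3$ surface over a finite field. We shall use the same freedom to control the $L$-function of a member of a given pencil of curves of genus one.

Fix a prime number $p\geq5$ and put $k:=\overline{\F}_p$. Let $C$ be a smooth projective connected curve over $k$ and $K:=k(C)$. We write $G_K$ for the absolute Galois group of $K$, and $K_v$ for the completion of $K$ at a closed point $v\in C$.

Consider a smooth projective geometrically connected surface $X$ over $K$ with a \textit{genus one fibration}
$$\pi\colon X\longrightarrow\PP^1_K,$$
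that is, a morphism whose generic fiber is a smooth geometrically connected curve of genus one. Let $E$ be the Jacobian of the generic fiber. It is an elliptic curve over $K(u)$, where $u$ is a coordinate on $\PP^1_K$. We shall impose the following conditions.

\begin{cond}\label{cond}\leavevmode
\begin{enumerate}
\item[(a)] Every geometric fiber of $\pi$ has a component of multiplicity one.
\item[(b)] The generic fiber of $\pi$ has a divisor of degree prime to $p$.
\item[(c)] The function $j(E)\in K(u)$ has a pole at a closed point which is separable over $K$.
\item[(d)] For some prime $\ell_0\neq p$, the space $H^2(X_{\overline K},\Q_{\ell_0}(1))^{G_K}$ is spanned by classes of divisors on $X$.
\end{enumerate}
\end{cond}

By (c) and the Lang--N\'eron theorem, the group $E(K(u))$ is finitely generated. We denote its rank by $r$.

Skorobogatov conjectured that, for $K3$ surfaces over number fields, every failure of the Hasse principle is explained by the Brauer--Manin obstruction \cite{Sko}. Over a global function field, a constant extension of degree $N$ multiplies the Brauer--Manin pairing of a given class with a given adelic point by $N$. Thus no single class obstructs over all constant extensions, and one is led to the following question.

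\begin{ques}\label{question}
Does a $K3$ surface over $K$ with a point over every $K_v$ have a point over $K$?
\end{ques}

Our main results are the following two theorems.

\begin{thm}\label{main}
Let $\pi\colon X\to\PP^1_K$ satisfy Condition \ref{cond}. Assume that $X(K_v)\neq\emptyset$ for every $v$.
\begin{enumerate}
\item If $r=0$, then $X(K)$ is Zariski dense in $X$, and $\pi(X(K))$ is dense in $\prod_v\pi(X(K_v))$.
\item If $r>0$, the same conclusions follow from the rank part of the Birch and Swinnerton-Dyer conjecture for elliptic curves over global fields of characteristic $p$.
\end{enumerate}
\end{thm}

\begin{thm}\label{K3}
Let $X$ be a $K3$ surface over $K$ such that $G_K$ has infinite image in $\mathrm{GL}(H^2(X_{\overline K},\Q_\ell))$ for some $\ell\neq p$. Assume that $X$ has a genus one fibration with a multisection of degree prime to $p$ and with a geometric fiber of type $\mathrm{I}_m$ or $\mathrm{I}^*_m$, where $p\nmid m$. Then Condition \ref{cond} holds.

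If moreover $\Pic(X)$ has rank $2$, or more generally if $r=0$, then the following assertions are equivalent:
\begin{itemize}
\item $X(K_v)\neq\emptyset$ for every $v$.
\item $X(K)\neq\emptyset$.
\item $X(K)$ is Zariski dense in $X$.
\end{itemize}
\end{thm}

Over number fields, the Hasse principle for pencils of curves of genus one was studied by Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CSS} and by Wittenberg \cite{Wit}. Their results concern $2$-coverings of elliptic curves with rational $2$-torsion, and assume Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. For Kummer varieties, see \cite{HS}, where only the second assumption is needed. As in these works, we look for a single fiber on which the torsor becomes trivial.

Over $K$, smooth projective separably rationally connected varieties have rational points \cite{GHS}, \cite{dJS}. For other varieties, the closest earlier result known to us is a theorem of Schoen \cite{Schoen}. It says that the Tate conjecture for divisors on surfaces implies an integral Tate conjecture for one-cycles over $k$. This gives conditional results on zero-cycles of degree one over $K$; see \cite{CTSz}. Theorem \ref{main} (1) is unconditional and produces rational points.

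\begin{rem}
Suppose that $X$ comes from a surface over a global field $\F_q(C)$. Theorem \ref{K3} then gives a point over $\F_{q^N}(C)$ for some $N$. We do not determine which $N$ occur, so we do not prove the function field analogue of Skorobogatov's conjecture. Our method also says nothing about Question \ref{question} for $K3$ surfaces without a genus one fibration.
\end{rem}

\begin{rem}
The proof depends on $k$ being algebraic over $\F_p$. Over $\C$, Graber, Harris, Mazur and Starr showed that a projective family acquires a section over every curve in the base only if it contains a dominant subfamily with rationally connected general fiber \cite{GHMS}.
\end{rem}

Let us describe the proof. The fibers $X_\sigma:=\pi^{-1}(\sigma)$ have points everywhere locally when $\sigma$ runs through a suitable affine space $T\subset K$ of finite dimension over $k$. Their minimal models form a family of surfaces over $k$. We show that the monodromy on the variable part of $H^2$ is open in an orthogonal group, and we arrange that this part has odd dimension. A Frobenius element close to the identity is then a rotation, and its axis consists of Tate classes. We place the axis so that there is an integral Tate class of degree one on the fibers. When $r=0$, the Jacobian of $X_\sigma$ has analytic rank one, and so this class is algebraic.

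The idea of creating Tate classes from orthogonal monodromy and the Chebotarev density theorem is due to Schoen \cite{Schoen}. The computation of monodromy groups by moments is due to Larsen and Katz \cite{Katz}.

The paper is organized as follows. Section \ref{divisors} collects facts on genus one fibrations, including Qiu's theorem in analytic rank one. Section \ref{orthogonal} contains two results on orthogonal monodromy. In Section \ref{family}, we construct $T$ and compute its monodromy. We prove Theorem \ref{main} in Section \ref{proof}. In Section \ref{applications}, we deduce Theorem \ref{K3} and give an application to hypersurfaces in $\PP^1\times\PP^1\times\PP^2$.

\section{Divisors on surfaces with a genus one fibration}\label{divisors}

In this section, we recall the relation between divisors, cohomology and $L$-functions.

Let $\Omega$ be an algebraically closed field of characteristic $p$. Let $f\colon Z\to B$ be a genus one fibration from a smooth projective surface over $\Omega$ to a smooth projective curve of genus $g$. We assume that the Jacobian $J$ of the generic fiber has non-constant $j$-invariant.

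Fix a prime $\ell\neq p$ and a dense open subset $\iota\colon B^\circ\hookrightarrow B$ over which $f$ is smooth. The sheaf $\mathscr V:=R^1f_*\Q_\ell|_{B^\circ}$ is absolutely irreducible by Igusa's theorem. We put
$$H_\ell(J):=H^1(B,\iota_*\mathscr V)(1).$$
This is the image of $H^1_c(B^\circ,\mathscr V)(1)$ in $H^1(B^\circ,\mathscr V)(1)$. The cup product gives it a nondegenerate symmetric bilinear form.

Let $N(Z)\subset\NS(Z)_\Q$ be the subspace spanned by a chosen ample class and the components of the fibers of $f$. By the Hodge index theorem, every subspace of $\NS(Z)_\Q$ containing $N(Z)$ is nondegenerate. The following facts are standard; see \cite{Tate}, \cite{Ulmer}.

\begin{prop}\label{standard}\leavevmode
\begin{enumerate}
\item We have $\NS(Z)_\Q/N(Z)\simeq J(\Omega(B))\otimes\Q$.
\item The orthogonal complement of $N(Z)$ in $H^2(Z,\Q_\ell(1))$ is isomorphic to $H_\ell(J)$.
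\item We have $\dim H_\ell(J)=4g-4+\mu+2\mu'$, where $\mu$ and $\mu'$ are the numbers of places of multiplicative and additive reduction of $J$.
\item If $\Omega=k$ and $f$ is defined over $\F_Q$, then $H_\ell(J)$ is pure of weight $0$ and
$$L(J/\F_Q(B),s)=\det(1-Q^{1-s}\Frob_Q;H_\ell(J)).$$
\end{enumerate}
The isomorphisms in (1) and (2) are Galois equivariant over any field of definition of $f$ and the ample class.
\end{prop}

Here and below, $\Frob$ is the geometric Frobenius. The next theorem is a consequence of the Gross--Zagier formula over function fields. For the non-vanishing results behind it, see \cite{UlmerNV}.

\begin{thm}[Qiu \cite{Qiu}]\label{GZ}
Let $J$ be an elliptic curve over a global function field $L$. If $L(J/L,s)$ has a simple zero at $s=1$, then $J(L)$ has rank one.
\end{thm}

We put $\Lambda_\ell(Z):=H^2(Z,\Z_\ell(1))/\mathrm{torsion}$. This lattice is unimodular by Poincar\'e duality. By the Kummer sequence, the cokernel of $\NS(Z)\otimes\Z_\ell\to H^2(Z,\Z_\ell(1))$ is the Tate module of $\Br(Z)$, which is torsion-free. Hence
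\begin{equation}\label{saturated}
\Lambda_\ell(Z)\cap(\NS(Z)\otimes\Q_\ell)=(\NS(Z)\otimes\Z_\ell)/\mathrm{torsion}.
\end{equation}

\begin{lem}\label{degree one}
Assume that $f$ is relatively minimal and that every fiber has a component of multiplicity one. Let $F$ be the class of a fiber. Then there exists $\xi\in\Lambda_\ell(Z)$ with $(\xi,F)=1$.
\end{lem}
\begin{proof}
Suppose not. By unimodularity, $F$ is divisible by $\ell$ in $\Lambda_\ell(Z)$. By \eqref{saturated}, there is a divisor $D$ such that $\ell D$ is numerically equivalent to $F$. As there are no multiple fibers, the canonical class $K_Z$ is numerically an integer multiple of $F$. Since $j(J)$ has a pole, $f$ has a singular fiber, so $\chi(\mathscr O_Z)>0$ by Noether's formula.

By the Riemann--Roch theorem, $\chi(\mathscr O_Z(D))=\chi(\mathscr O_Z)>0$. Hence $D$ or $K_Z-D$ is linearly equivalent to an effective divisor $D'$. We have $(D',F)=(D',D')=0$, so $D'$ is a rational combination of fibers by Zariski's lemma. The coefficients are integers because every fiber has a component of multiplicity one. Thus $D$ is numerically an integer multiple of $F$, a contradiction.
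\end{proof}

\section{Orthogonal groups and Frobenius elements}\label{orthogonal}

In this section, $T$ is a smooth geometrically connected variety of positive dimension over $\F_q$. The letter $Q$ runs through the powers of $q$.

First, we give a criterion for large monodromy. If $W$ is a nondegenerate quadratic space of dimension at least $4$, the invariants of $\OO(W)$ in $W^{\otimes8}$ have dimension $105$. This is the number of ways to divide eight objects into pairs. We use the orthogonal case of Larsen's eighth moment conjecture.

\begin{thm}[Guralnick--Tiep {\cite[Theorem 1.4]{GT}}]\label{GT}
Let $W$ be a nondegenerate quadratic space of dimension at least $5$ over $\C$. Let $G\subset\OO(W)$ be a closed subgroup with reductive identity component. If $\dim(W^{\otimes8})^G\leq105$, then $G$ contains $\SO(W)$.
\end{thm}

\begin{lem}\label{moments}
Let $r\geq0$ be an integer. Let $\mathscr H$ be a lisse $\Q_\ell$-sheaf on $T$ of rank at least $r+5$, with a nondegenerate symmetric pairing into $\Q_\ell$. Assume that $\mathscr H$ is pure of weight $0$ and that its Frobenius traces $h(t)$ are rational numbers. Assume also that
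$$\lim_{Q\to\infty}\frac1{\#T(\F_Q)}\sum_{t\in T(\F_Q)}h(t)=r,\qquad
\limsup_{Q\to\infty}\frac1{\#T(\F_Q)}\sum_{t\in T(\F_Q)}(h(t)-r)^8\leq105.$$
Then there is an orthogonal decomposition $\mathscr H=\mathscr I\oplus\mathscr W$ with the following properties:
\begin{itemize}
\item $\mathscr I$ has rank $r$, and all its Frobenius eigenvalues are $1$.
\item The Zariski closure of the geometric monodromy of $\mathscr W$ contains the special orthogonal group.
\end{itemize}
\end{lem}
\begin{proof}
Fix an isomorphism $\overline\Q_\ell\simeq\C$. Let $\mathscr G$ be any lisse sheaf on $T$ which is pure of weight $0$. By \cite[3.4.1]{Deligne}, it is geometrically semisimple. Let $\lambda_1,\dotsc,\lambda_e$ be the eigenvalues of $\Frob_q$ on its geometric invariants. They have absolute value one. By the trace formula and \cite[3.3.1]{Deligne}, the average of the traces of $\mathscr G$ over $T(\F_{q^N})$ is $\sum_i\lambda_i^N+o(1)$. The real part of $\sum_i\lambda_i^N$ has upper limit $e$. The Ces\`aro means of $\sum_i\lambda_i^N$ tend to the number of $i$ with $\lambda_i=1$.

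Let $\mathscr I$ be the geometric invariants of $\mathscr H$. The case $\mathscr G=\mathscr H$ gives the first property. By semisimplicity, $\mathscr I$ is nondegenerate. Its orthogonal complement $\mathscr W$ has traces $h(t)-r$. The case $\mathscr G=\mathscr W^{\otimes8}$ shows that the geometric invariants of $\mathscr W^{\otimes8}$ have dimension at most $105$. We conclude by Theorem \ref{GT}.
\end{proof}

Next, we find Frobenius elements with a prescribed fixed vector. This is a variant of the argument in \cite{Schoen}.

\begin{prop}\label{axis}
Let $\Sigma$ be a finite set of primes different from $p$. For each $\ell\in\Sigma$, let $\Lambda_\ell$ be a finite free $\Z_\ell$-module with a continuous action of $\pi_1(T)$, and let
$$\Lambda_\ell\otimes\Q_\ell=A_\ell\oplus V_\ell$$
be a stable decomposition. Assume the following:
\begin{itemize}
\item The action on $A_\ell$ is trivial.
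\item $V_\ell$ has odd dimension at least $5$ and has an invariant nondegenerate quadratic form.
\item The Zariski closure of the image of $\pi_1(T)$ in $\OO(V_\ell)$ contains $\SO(V_\ell)$.
\end{itemize}
Let $\xi_\ell\in\Lambda_\ell$ be given. Then there is a Zariski dense set of closed points $t\in T$ such that, for every $\ell\in\Sigma$,
\begin{enumerate}
\item $1$ is a simple root of the characteristic polynomial of $\Frob_t$ on $V_\ell$, and
\item $\Frob_t$ fixes an element of $\Lambda_\ell\cap(\xi_\ell+V_\ell)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Gamma$ be the image of $\pi_1(T)$ in $\prod_{\ell\in\Sigma}\OO(V_\ell)$. We claim that $\Gamma$ is open. Its projection to $\OO(V_\ell)$ is an infinite compact $\ell$-adic Lie group. The Lie algebra of this projection is stable under $\SO(V_\ell)$ by Zariski density. It is therefore a nonzero ideal of the simple Lie algebra $\mathfrak{so}(V_\ell)$, so the projection is open. Some open subgroup of $\Gamma$ is contained in a product $\prod_\ell P_\ell$, where $P_\ell$ is a pro-$\ell$ group. A closed subgroup of such a product is the product of its projections. This proves the claim.

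Write $\xi_\ell=a_\ell+v_\ell$ with $a_\ell\in A_\ell$ and $v_\ell\in V_\ell$. Put
$$B_\ell:=\{w\in V_\ell\mid a_\ell+w\in\Lambda_\ell\}.$$
This is a nonempty open subset of $V_\ell$ stable under $\Gamma$. Let $\Theta_\ell$ be the set of $\gamma\in\SO(V_\ell)$ such that $1$ is a simple root of the characteristic polynomial and $\ker(\gamma-1)$ meets $B_\ell$. Since $\dim V_\ell$ is odd, every element of $\SO(V_\ell)$ has the eigenvalue $1$. Simplicity of this eigenvalue is an open condition, and under it the eigenline varies continuously. Hence $\Theta_\ell$ is open.

Choose an anisotropic vector $w\in B_\ell$. Its orthogonal complement in $V_\ell$ is an orthogonal sum of nondegenerate planes. The special orthogonal group of each plane is a one-dimensional torus, so it contains elements arbitrarily close to the identity without the eigenvalue $1$. Extending them by the identity on $\Q_\ell w$, we obtain elements of $\Theta_\ell$ arbitrarily close to the identity.

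It follows that $\Gamma\cap\prod_\ell\Theta_\ell$ is a nonempty open subset of $\Gamma$ stable under conjugation. By the Chebotarev density theorem, it contains the Frobenius element of a closed point of any given dense open subset of $T$.
\end{proof}

\section{Construction of locally soluble fibers with large monodromy}\label{family}

In this section, $\pi\colon X\to\PP^1_K$ satisfies Condition \ref{cond}, and $X(K_v)\neq\emptyset$ for every $v$. We fix a finite set $S_0$ of closed points of $C$. For each $v\in S_0$, we fix an open subset $O_v\subset\PP^1(K_v)$ meeting $\pi(X(K_v))$. For $\sigma\in K$ such that $X_\sigma$ is smooth, we denote the Jacobian of $X_\sigma$ by $E_\sigma$.

First, we choose a model. After a change of coordinate, the pole in Condition \ref{cond} (c) is defined by a monic separable irreducible polynomial $P_1\in K[u]$. Take an equation
$$y^2=x^3+\alpha(u)x+\beta(u)\qquad(\alpha,\beta\in K[u])$$
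for $E$, and put $\delta:=4\alpha^3+27\beta^2$. The polynomials $\alpha,\beta,\delta$ are nonzero because $j(E)$ is non-constant. Let $P_1,\dotsc,P_s\in K[u]$ be distinct monic irreducible polynomials which include all irreducible factors of $\alpha\beta\delta$, and such that $\pi$ is smooth over the complement of their zeros in $\A^1_K$.

We take a nonempty finite set $S\supset S_0$ so large that the following hold over $C^\circ:=C\setminus S$.
\begin{itemize}
\item The $P_i$ have coefficients in $\mathscr O(C^\circ)$, and the leading coefficients of $\alpha,\beta,\delta$ are units of this ring.
\item The curves $\Delta_i\subset\A^1\times C^\circ$ defined by the $P_i$ are smooth over $k$ and pairwise disjoint, and $\Delta_1$ is \'etale over $C^\circ$.
\item The map $\pi$ extends to $\mathscr X\to\PP^1\times C^\circ$, where $\mathscr X$ is smooth and projective over $C^\circ$. The smooth locus of this extension surjects onto $\PP^1\times C^\circ$. Here we use Condition \ref{cond} (a).
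\item Over $U:=(\A^1\times C^\circ)\setminus\bigcup_i\Delta_i$, the extension is a smooth family of curves of genus one, with Jacobian given by the above equation.
\item Let $E^c$ be the Jacobian of the generic fiber of $\mathscr X_c\to\PP^1$. The spaces $H_{\ell_0}(E^c)$ are the stalks of a lisse sheaf $\mathscr T$ on $C^\circ$, whose generic stalk is $H_{\ell_0}(E_{\overline K(u)})$. This is possible by generic base change.
\end{itemize}

For each $v\in S$, choose $u_v\in K_v\cap\pi(X(K_v))$ with $P_i(u_v)\neq0$ for all $i$, and with $u_v\in O_v$ if $v\in S_0$. This is possible since $X$ is smooth. By the implicit function theorem, there is an integer $m$ with the following property. For $v\in S$, every $\sigma\in K_v$ with $v(\sigma-u_v)\geq m$ lies in $\pi(X(K_v))$, lies in $O_v$ if $v\in S_0$, and satisfies
\begin{equation}\label{valuations}
v(P_i(\sigma))=v(P_i(u_v))\qquad(1\leq i\leq s).
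\end{equation}

Choose distinct points $c_\infty,c_0\in C^\circ$ and put $C':=C^\circ\setminus\{c_\infty,c_0\}$. Let $z$ be a uniformizer at $c_0$. Since $\Delta_1$ is \'etale over $C^\circ$, the polynomial $P_1$ has a root $\rho\in k[[z]]$, which is simple modulo $z$. For an integer $d$, we define two sets.
\begin{itemize}
\item $T_+$ consists of the $\sigma\in K$ which are regular on $C^\circ\setminus\{c_\infty\}$, have a pole of order at most $d$ at $c_\infty$, and satisfy $v(\sigma-u_v)\geq m$ for all $v\in S$.
\item $T_-$ consists of the $\sigma\in T_+$ with $\sigma\equiv\rho+z^2\pmod{z^3}$.
\end{itemize}
We take $d$ large. By the Riemann--Roch theorem, $T_+$ and $T_-$ are affine spaces over $k$ of positive dimension, whose general members have a pole of order exactly $d$ at $c_\infty$. In either space, the values and first derivatives of $\sigma$ at any eight points of $C'$ can be prescribed arbitrarily. In $T_+$, so can the value at $c_0$.

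\begin{lem}\label{local}
For every $\sigma\in T_+$, the curve $X_\sigma$ is smooth and has a point over every $K_v$.
\end{lem}
\begin{proof}
Smoothness follows from \eqref{valuations}. For $v\in S$, a local point exists by the choice of $m$. For $v\in C^\circ$, the graph of $\sigma$ gives a point of $\PP^1\times C^\circ$ with values in the valuation ring of $K_v$. Its reduction lifts to the smooth locus of $\mathscr X\to\PP^1\times C^\circ$ since $k$ is algebraically closed. We conclude by Hensel's lemma.
\end{proof}

The tangency imposed in $T_-$ serves to change a parity.

\begin{lem}\label{parity}
Let $\sigma_+\in T_+$ and $\sigma_-\in T_-$ be general members. If $d$ is large, then $E_{\sigma_+}$ and $E_{\sigma_-}$ have non-constant $j$-invariants. Moreover, the dimensions of $H_\ell(E_{\sigma_+})$ and $H_\ell(E_{\sigma_-})$ are at least $r+5$ and have different parities.
\end{lem}
\begin{proof}
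If $P_i(\sigma)$ has a multiple zero at $c\in C'$, the graph of $\sigma$ is tangent to $\Delta_i$ at a point above $c$. Tangency at a given point of $\Delta_i$ is either impossible or imposes two independent conditions on $\sigma$. As $\Delta_i$ is a curve, the zeros of $P_i(\sigma_\pm)$ in $C'$ are simple.

By \eqref{valuations}, both $P_i(\sigma_+)$ and $P_i(\sigma_-)$ have
$$n_i:=d\deg P_i-\sum_{v\in S}v(P_i(u_v))$$
zeros in $C'\cup\{c_0\}$, counted with multiplicity. The function $P_1(\sigma_-)$ has a double zero at $c_0$, and the other functions $P_i(\sigma_\pm)$ do not vanish there. Every zero of $P_1(\sigma_\pm)$ in $C'$ is a pole of $j(E_{\sigma_\pm})$. Since $n_1$ tends to infinity with $d$, the $j$-invariants are non-constant, and the lower bound follows from Proposition \ref{standard} (3).

It remains to compare the numbers of multiplicative places. Since $p\geq5$ and $k$ is algebraically closed, $E_\sigma$ has multiplicative reduction at $v$ if and only if $v(j(E_\sigma))<0$ and $v(\beta(\sigma))$ is even. For a given $v$, this depends only on the integers $v(P_i(\sigma))$. Thus the places in $S\cup\{c_\infty\}$ contribute equally for $\sigma_+$ and $\sigma_-$.

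A simple zero of $P_i(\sigma)$ in $C'$ contributes a number $\epsilon_i\in\{0,1\}$ which depends only on $i$. The double zero of $P_1(\sigma_-)$ is a multiplicative place. Hence the number of multiplicative places for $\sigma_-$ minus that for $\sigma_+$ is $1-2\epsilon_1$. This is odd, and we conclude by Proposition \ref{standard} (3).
\end{proof}

From now on, $d$ is fixed. Let $T$ be the one of $T_+$ and $T_-$ whose general member has $\dim H_\ell(E_\sigma)-r$ odd. Choose a finite field $\F_q$ over which $C$, the points of $S\cup\{c_\infty,c_0\}$, the map $\mathscr X\to\PP^1\times C^\circ$, the $P_i$ and $T$ are defined. We also require that an ample divisor on $X$, and divisors spanning the space in Condition \ref{cond} (d), are defined over $\F_q(C)$.

For a power $Q$ of $q$ and $(u,c)\in\F_Q\times C'(\F_Q)$, we put
$$a(u,c):=\begin{cases}Q+1-\#\mathscr X_{(u,c)}(\F_Q)&((u,c)\in U),\\0&((u,c)\notin U),\end{cases}
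\qquad b(c):=\frac1Q\sum_{u\in\F_Q}a(u,c).$$
We have $|a(u,c)|\leq2Q^{1/2}$. In the estimates below, the implied constants are independent of $Q$, $c$ and $\sigma$.

\begin{lem}\label{sums}
We have $b(c)=O(1)$ and
$$\sum_c b(c)=-rQ+O(Q^{1/2}),\qquad\sum_{u,c}a(u,c)^2=Q^3+O(Q^{5/2}).$$
\end{lem}
\begin{proof}
We apply the trace formula on the fiber $\PP^1\times\{c\}$. It has a bounded number of points outside $U$, and each contributes $O(Q^{1/2})$. Hence
$$b(c)=-\tr(\Frob_c;\mathscr T)+O(Q^{-1/2}).$$
Since $\mathscr T$ is pure of weight $0$, we obtain $b(c)=O(1)$.

By Proposition \ref{standard} (2), the generic stalk of $\mathscr T$ is the orthogonal complement of $N(X_{\overline K})$. By Condition \ref{cond} (d), its $G_K$-invariants are spanned by the projections of classes in $\Pic(X)$. The group $\Pic(X)$ surjects onto the Picard group of the generic fiber of $\pi$, whose degree zero part has finite index in $E(K(u))$. By Proposition \ref{standard} (1), the $G_K$-invariants therefore have dimension $r$. Frobenius acts trivially on them by our choice of $q$. The trace formula on $C'$ and Deligne's bounds now give
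$$\sum_c\tr(\Frob_c;\mathscr T)=rQ+O(Q^{1/2}).$$
This proves the first formula.

The function $a$ is the trace function of a geometrically irreducible lisse sheaf $\mathscr V$ of rank $2$ and weight $1$ on the part of $U$ above $C'$. The geometric coinvariants of $\mathscr V\otimes\mathscr V$ are $\Q_{\ell_0}(-1)$. The second formula follows from the trace formula on this surface and Deligne's bounds.
\end{proof}

Fix a prime $\ell\neq p$. We apply generic base change to the family of open curves $\{c\in C'\mid(\sigma(c),c)\in U\}$ over $T$. On a dense open subset $T^\circ\subset T$, we obtain a lisse sheaf $\mathscr H_\ell$ with stalks $H_\ell(E_\sigma)$. It is pure of weight $0$, has rational traces, and carries a nondegenerate symmetric pairing. Now we can prove the main result of this section.

\begin{prop}\label{big}
The sheaf $\mathscr H_\ell$ satisfies the assumptions of Lemma \ref{moments}. In the resulting decomposition $\mathscr H_\ell=\mathscr I_\ell\oplus\mathscr W_\ell$, the rank of $\mathscr W_\ell$ is odd and at least $5$.
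\end{prop}
\begin{proof}
The assertions on the rank follow from Lemma \ref{parity} and the choice of $T$. We write $\EE$ for the average over $\sigma\in T(\F_Q)$, and put
$$y_c(\sigma):=\frac{b(c)-a(\sigma(c),c)}{Q},\qquad Y(\sigma):=\sum_{c\in C'(\F_Q)}y_c(\sigma).$$
By the trace formula on $C$ and Lemma \ref{sums}, we have
\begin{equation}\label{trace}
\tr(\Frob_\sigma;\mathscr H_\ell)=r+Y(\sigma)+O(Q^{-1/2})\qquad(\sigma\in T^\circ(\F_Q)).
\end{equation}

Evaluation at eight distinct points of $C'(\F_Q)$ is a surjective affine map $T(\F_Q)\to\F_Q^8$. Hence any eight of the $y_c$ are independent random variables. By Lemma \ref{sums}, we have
$$\EE(y_c)=0,\qquad y_c=O(Q^{-1/2}),\qquad\sum_c\EE(y_c^2)=1+O(Q^{-1/2}).$$
In particular, $\EE(Y)=0$ and $\EE(Y^2)=O(1)$. The complement of $T^\circ(\F_Q)$ in $T(\F_Q)$ has density $O(Q^{-1})$. By the Cauchy--Schwarz inequality, the average of $Y$ over $T^\circ(\F_Q)$ tends to $0$. With \eqref{trace}, this gives the first limit in Lemma \ref{moments}.

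We expand $\EE(Y^8)$ as the sum of the terms $\EE(y_{c_1}\dotsm y_{c_8})$, and group them by the partition of $\{1,\dotsc,8\}$ recording which of the $c_i$ coincide.
\begin{itemize}
\item A partition with a block of size one contributes $0$, by independence.
\item A partition with at most three blocks has $O(Q^3)$ terms of size $O(Q^{-4})$. It contributes $O(Q^{-1})$.
\item Each of the $105$ partitions into four pairs contributes
$$\Big(\sum_c\EE(y_c^2)\Big)^4+O(Q^{-1})=1+o(1).$$
\end{itemize}
Thus $\EE(Y^8)$ tends to $105$. Since $Y^8\geq0$, its average over $T^\circ(\F_Q)$ has upper limit at most $105$. The second assumption of Lemma \ref{moments} follows from \eqref{trace} and Minkowski's inequality.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

In this section, we combine the preceding results. We keep the notation of Section \ref{family}. It is enough to find infinitely many $\sigma\in T(k)$ such that $X_\sigma(K)$ is infinite. Indeed, this gives the Zariski density. It also gives the density of $\pi(X(K))$, because every such $\sigma$ lies in $O_v$ for all $v\in S_0$.

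By Condition \ref{cond} (b), there is a line bundle on $X$ whose degree $n$ on the fibers of $\pi$ is positive and prime to $p$. Let $\Sigma$ be the set of primes dividing $2n$. We choose the same open subset $T^\circ$ for all $\ell\in\Sigma$.

First, we form a family of surfaces. Let $\Omega$ be an algebraic closure of $k(T)$, and $\eta\in\Omega(C)$ the generic member of $T$. Let $Z\to C_\Omega$ be the relatively minimal smooth projective model of $X_\eta$. Since $T(k)$ is infinite, $\eta$ is transcendental over $K$. Hence $E(K(u))$ injects into $E_\eta(\Omega(C))$. Let $A\subset\NS(Z)_\Q$ be the inverse image of $E(K(u))\otimes\Q$ under the isomorphism of Proposition \ref{standard} (1). It is nondegenerate and contains $N(Z)$ with codimension $r$.

These objects are defined over a finite extension of $k(T)$. After enlarging $q$, we can spread them out. We obtain a smooth geometrically connected variety $T_1$ over $\F_q$, a dominant quasi-finite map $T_1\to T^\circ$, written $t\mapsto\sigma_t$, and a smooth projective family $\mathscr Z\to T_1$ with a map to $C\times T_1$. After shrinking $T_1$, we may assume the following.
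\begin{itemize}
\item For every geometric point $t$, the fibration $Z_t\to C$ is the relatively minimal model of $X_{\sigma_t}$, and $j(E_{\sigma_t})$ is non-constant.
\item The components of the reducible fibers of $Z$ specialize bijectively to those of $Z_t$, and the chosen ample class remains ample.
\item The spaces $A$ and $N(Z)$ are spanned by classes of line bundles on $\mathscr Z$.
\end{itemize}

Fix a base point $t_0\in T_1(k)$. For $\ell\in\Sigma$, the group $\pi_1(T_1)$ acts on $\Lambda_\ell:=\Lambda_\ell(Z_{t_0})$. We have an orthogonal decomposition
$$\Lambda_\ell\otimes\Q_\ell=A_\ell\oplus V_\ell,$$
where $A_\ell:=A\otimes\Q_\ell$ has the trivial action. By Proposition \ref{standard} (2), for every closed point $t\in T_1$ we have
\begin{equation}\label{charpoly}
\det(x-\Frob_t;H_\ell(E_{\sigma_t}))=(x-1)^r\det(x-\Frob_t;V_\ell).
\end{equation}
Hence $V_\ell$ and the pull-back of $\mathscr W_\ell$ have the same characteristic polynomials of Frobenius. By the Chebotarev density theorem, they have the same semisimplification. Both are geometrically semisimple, so they are geometrically isomorphic. The image of $\pi_1(T_{1,k})$ in $\pi_1(T^\circ_k)$ has finite index. By Proposition \ref{big}, the dimension of $V_\ell$ is odd and at least $5$, and the Zariski closure of its monodromy contains $\SO(V_\ell)$.

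Next, we choose a member of the family. By Lemma \ref{local}, every fiber of $Z_{t_0}\to C$ has a component of multiplicity one. By Lemma \ref{degree one}, there is $\xi_\ell\in\Lambda_\ell$ with $(\xi_\ell,F)=1$. We apply Proposition \ref{axis} to these elements. Let $t$ be one of the resulting closed points, with residue field $\F_Q$. We choose a $k$-point above it, also denoted by $t$, and put $\sigma:=\sigma_t$. Since $F\in A$ is orthogonal to $V_\ell$, we obtain classes
$$\xi'_\ell\in\Lambda_\ell(Z_t),\qquad\Frob_t(\xi'_\ell)=\xi'_\ell,\qquad(\xi'_\ell,F)=1\qquad(\ell\in\Sigma).$$

Finally, we show that these classes are algebraic. By \eqref{charpoly} and Proposition \ref{axis} (1), the function $L(E_\sigma/\F_Q(C),s)$ vanishes to order exactly $r+1$ at $s=1$. Therefore $E_\sigma(\F_Q(C))$ has rank $r+1$. This is Theorem \ref{GZ} when $r=0$, and is our assumption when $r>0$.

By Proposition \ref{standard} (1), the Frobenius invariants in $\NS(Z_t)_\Q$ have dimension $\dim A+1$. The Frobenius invariants in $H^2(Z_t,\Q_\ell(1))$ have the same dimension. Thus $\xi'_\ell$ lies in $\NS(Z_t)\otimes\Q_\ell$. By \eqref{saturated}, it is a $\Z_\ell$-linear combination of divisor classes. Hence some divisor on $Z_t$ has degree prime to $\ell$ on the fibers.

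The curve $X_\sigma$ over $K$ therefore has a divisor of degree prime to $\ell$ for each $\ell$ dividing $n$. It also has a divisor of degree $n$, so it has one of degree one. By the Riemann--Roch theorem, $X_\sigma(K)\neq\emptyset$. Then $X_\sigma\simeq E_\sigma$, and $X_\sigma(K)$ is infinite because $E_\sigma$ has positive rank. The points $t$ are Zariski dense in $T_1$, so infinitely many $\sigma$ arise in this way. This proves Theorem \ref{main}. \qed

\section{Rational points on $K3$ surfaces and sections of hypersurfaces}\label{applications}

In this section, we verify Condition \ref{cond} in two situations. For $K3$ surfaces, we use two known results.
\begin{itemize}
\item The Tate conjecture holds for $K3$ surfaces over finitely generated fields of odd characteristic \cite{MP}.
\item For a $K3$ surface over a finite field, the eigenvalues of Frobenius on $H^2(-,\Q_\ell(1))$ which are not roots of unity are the roots of a power of one irreducible polynomial over $\Q$; see \cite[Theorem 1]{Taelman} and \cite[Condition 1.1]{Ito}.
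\end{itemize}

\begin{lem}\label{fixed part}
Let $X$ be a $K3$ surface over $K$. If $G_K$ acts on $H:=H^2(X_{\overline K},\Q_\ell(1))$ with infinite image, then $H^{G_K}$ is spanned by classes of divisors on $X$.
\end{lem}
\begin{proof}
We extend $X$ to a family of $K3$ surfaces over an open curve $C^\circ$ defined over $\F_q$. Let $\varphi$ be the action of $\Frob_q$ on $W:=H^{G_K}$.

Suppose that $\varphi$ has an eigenvalue $\lambda$ which is not a root of unity. For each $c\in C^\circ(\F_{q^N})$, the number $\lambda^N$ is an eigenvalue of $\Frob_c$ on $H$. In particular, $\lambda$ is algebraic. Every eigenvalue of $\Frob_c$ is then either the $N$-th power of a conjugate of $\lambda$, or a root of unity of degree at most $22$. Hence the points of $C^\circ(\F_{q^N})$ give at most $M$ characteristic polynomials, where $M$ does not depend on $N$.

On the other hand, the elements of $G_K$ have infinitely many characteristic polynomials on $H$. Otherwise, an open normal subgroup would act unipotently, hence trivially by semisimplicity \cite[3.4.1]{Deligne}. Choose $e$ such that more than $M$ of these polynomials are distinct modulo $\ell^e$. If $N$ is sufficiently divisible, the groups $\pi_1(C^\circ_{\F_{q^N}})$ and $G_K$ have the same image modulo $\ell^e$. If $N$ is also large, every conjugacy class of this image is the Frobenius class of a point of $C^\circ(\F_{q^N})$, by the Chebotarev density theorem. This is a contradiction.

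After enlarging $q$, we may therefore assume that $\varphi$ is unipotent. By the Tate conjecture over $\F_q(C)$, the space $W^\varphi$ is spanned by divisor classes. It is nondegenerate by the Hodge index theorem. Its orthogonal complement in $W$ is stable under the unipotent operator $\varphi$ and has no nonzero fixed vector. Hence $W=W^\varphi$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{K3}]
A genus one fibration on a $K3$ surface is relatively minimal and has no multiple fibers. Every Kodaira type has a component of multiplicity one, so Condition \ref{cond} (a) holds. Part (b) is assumed. At a geometric fiber of type $\mathrm I_m$ or $\mathrm I^*_m$, the function $j(E)\in\overline K(u)$ has a pole of order $m$. Above an inseparable closed point of $\PP^1_K$, this order would be divisible by $p$. This proves (c), and (d) is Lemma \ref{fixed part}.

If $\Pic(X)$ has rank $2$, the Picard group of the generic fiber of $\pi$ has rank one, so $r=0$. The equivalence now follows from Theorem \ref{main} (1).
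\end{proof}

We end with a case in which local points exist automatically. For $b=2$, the general fiber of $f$ below is a $K3$ surface. For $b\geq3$, it has Kodaira dimension one.

\begin{thm}\label{hypersurface}
Let $a,b\geq1$, and let $Y\subset\PP^1\times\PP^1\times\PP^2$ be a smooth hypersurface of tridegree $(a,b,3)$ over $k$. Let $f\colon Y\to\PP^1$ be the first projection. Assume that some fiber of $f$ is a smooth surface whose fibration in plane cubics has an irreducible nodal member. Then $f$ has a section, and the union of its sections is Zariski dense in $Y$.
\end{thm}
\begin{proof}
Let $X$ be the generic fiber of $f$, and $\pi\colon X\to\PP^1_K$ the second projection. The surface $X$ is smooth, and $\pi$ is a genus one fibration whose fibers are plane cubics. Thus Condition \ref{cond} (b) holds.

A plane cubic without a reduced component is a triple line $3L$. If it were a fiber, we would have $(L,L)=(L,K_X)=0$, contrary to the adjunction formula. This proves (a). The node of the given member is a nondegenerate critical point, so it persists in nearby fibers of $f$. Hence $\pi$ has a geometric fiber of type $\mathrm I_1$, and (c) holds.

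By the weak Lefschetz theorem, $H^2(Y,\Z_3(1))$ is freely generated by the three hyperplane classes $h_1,h_2,h_3$. By the global invariant cycle theorem \cite{Deligne}, the space $H^2(X_{\overline K},\Q_3(1))^{G_K}$ is spanned by $h_2$ and $h_3$. Hence (d) holds, $\Pic(X)$ has rank $2$, and $r=0$.

Let $D$ be an irreducible component of a fiber of $f$. Its class vanishes on the other fibers, so it equals $xh_1$ for some $x\in\Z_3$. The intersection number $D\cdot h_2\cdot h_3=3x$ is an integer, and hence $x\in\Z$. Intersecting with the square of an ample class, we see that $x\geq1$. The whole fiber has class $h_1$, so it is integral. By Hensel's lemma, $X(K_v)\neq\emptyset$ for every $v$. We conclude by Theorem \ref{main} (1).
\end{proof}

\begin{thebibliography}{99}
\bibitem{CSS} J.-L.~Colliot-Th\'el\`ene, A.~N.~Skorobogatov, P.~Swinnerton-Dyer, \textit{Hasse principle for pencils of curves of genus one whose Jacobians have rational $2$-division points}, Invent. Math. \textbf{134} (1998), 579--650.

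\bibitem{CTSz} J.-L.~Colliot-Th\'el\`ene, T.~Szamuely, \textit{Autour de la conjecture de Tate \`a coefficients $\Z_\ell$ pour les vari\'et\'es sur les corps finis}, The geometry of algebraic cycles, Clay Math. Proc. \textbf{9} (2010), 83--98.

\bibitem{dJS} A.~J.~de Jong, J.~Starr, \textit{Every rationally connected variety over the function field of a curve has a rational point}, Amer. J. Math. \textbf{125} (2003), 567--580.

\bibitem{Deligne} P.~Deligne, \textit{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{GHMS} T.~Graber, J.~Harris, B.~Mazur, J.~Starr, \textit{Rational connectivity and sections of families over curves}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005), 671--692.

\bibitem{GHS} T.~Graber, J.~Harris, J.~Starr, \textit{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem{GT} R.~M.~Guralnick, P.~H.~Tiep, \textit{Decompositions of small tensor powers and Larsen's conjecture}, Represent. Theory \textbf{9} (2005), 138--208.

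\bibitem{HS} Y.~Harpaz, A.~N.~Skorobogatov, \textit{Hasse principle for Kummer varieties}, Algebra Number Theory \textbf{10} (2016), 813--841.

\bibitem{Ito} K.~Ito, \textit{Unconditional construction of $K3$ surfaces over finite fields with given $L$-function in large characteristic}, arXiv:1612.05382.

\bibitem{Katz} N.~M.~Katz, \textit{Moments, monodromy, and perversity: a Diophantine perspective}, Ann. of Math. Stud. \textbf{159}, Princeton Univ. Press, 2005.

\bibitem{MP} K.~Madapusi Pera, \textit{The Tate conjecture for $K3$ surfaces in odd characteristic}, Invent. Math. \textbf{201} (2015), 625--668.

\bibitem{Qiu} C.~Qiu, \textit{The Gross--Zagier--Zhang formula over function fields}, Math. Ann. \textbf{384} (2022).

\bibitem{Schoen} C.~Schoen, \textit{An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields}, Math. Ann. \textbf{311} (1998), 493--500.

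\bibitem{Sko} A.~N.~Skorobogatov, \textit{Diagonal quartic surfaces}, Oberwolfach Report 33/2009.

\bibitem{Taelman} L.~Taelman, \textit{$K3$ surfaces over finite fields with given $L$-function}, Algebra Number Theory \textbf{10} (2016), 1133--1146.

\bibitem{Tate} J.~Tate, \textit{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki, Exp. 306 (1966).

\bibitem{UlmerNV} D.~Ulmer, \textit{Geometric non-vanishing}, Invent. Math. \textbf{159} (2005), 133--186.

\bibitem{Ulmer} D.~Ulmer, \textit{Curves and Jacobians over function fields}, Arithmetic geometry over global function fields, Birkh\"auser, 2014.

\bibitem{Wit} O.~Wittenberg, \textit{Intersections de deux quadriques et pinceaux de courbes de genre $1$}, Lecture Notes in Math. \textbf{1901}, Springer, 2007.
\end{thebibliography}
\end{document}
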